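\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{mainthrm}[thrm]{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thrm]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Nearly optimal discrepancy in many Cantor series bases at once}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For any countable family of Cantor series bases with $\log q_n\le n^{O(1)}$, we show that there are real numbers whose orbits have discrepancy $O((\log N)^{25}/N)$ in every base of the family. This is optimal up to the power of the logarithm. These numbers form a set of full Hausdorff dimension, which has a computable member when the family is computable. The result follows from a general theorem on dilated sequences, proved by balancing vector valued martingales.
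\end{abstract}

\section{Introduction}

This paper contains one general theorem and five applications. We state the theorem, discuss each application together with its history, and then give the proofs.

A \textbf{basic sequence} is a sequence $Q=\{q_n\}$ of integers $q_n\ge2$. Put $Q_n=q_1\cdots q_n$. Each real $x$ has a $Q$-Cantor series expansion $x=E_0+\sum_{n\ge1}E_n/Q_n$ with digits $0\le E_n<q_n$. Its \textbf{orbit} is $\mathscr O_Q(x)=\{Q_nx \bmod 1\}$, and $x$ is \textbf{$Q$-distribution normal} if the orbit is uniformly distributed. When $q_n=b$ for all $n$, this is normality in base $b$.

D. Airey and B. Mance \cite{AM} showed that when $q_n\to\infty$, the distribution of $\mathscr O_Q(x)$ can be prescribed along many subsequences at once on a set of full Hausdorff dimension. Their method uses the fact that $Q_nx\bmod 1$ lies within $1/q_{n+1}$ of $E_{n+1}/q_{n+1}$, so the points of the orbit can be placed one at a time. This freedom is lost when $Q$ is bounded or when a second base is present. We ask how evenly the orbits can still be distributed.

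For a finite list $z$ of $N$ real numbers, put
\[
\mathcal D(z)=\sup_I\big|\#\{n: z_n\bmod 1\in I\}-N|I|\big|,
\]
where $I$ ranges over arcs of $\mathbb R/\mathbb Z$. The \textbf{discrepancy} of an infinite sequence is $D_N=\mathcal D(z_1,\dots,z_N)/N$. By a theorem of W. M. Schmidt \cite{Schmidt}, every sequence has $D_N\gg(\log N)/N$ infinitely often. By a theorem of W. Philipp \cite{Philipp}, the upper order of $D_N(\mathscr O_Q(x))$ is $\sqrt{(\log\log N)/N}$ for almost every $x$. So the sets we construct have measure zero.

Let $1\le\lambda_1\le\lambda_2\le\cdots$ be real numbers tending to infinity. Throughout, $H$ denotes one of the numbers $2,4,8,\dots$, and \textbf{block $H$} is the set of indices $k$ with $H/2<k\le H$.

\begin{definition}
For $y\ge\lambda_{H/2}$, let $r(H,y)$ be the number of indices $k$ in block $H$ such that
\[
y\le|h\lambda_k-h'\lambda_l|\le Hy
\]
for some $l\le k$ in block $H$ and some integers $1\le h\le H$, $|h'|\le H$. The \textbf{resonance number} $R(N)$ is the maximum of $r(H,y)$ over $H\le2N$ and $y\ge\lambda_{H/2}$.
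\end{definition}

Thus $R$ is small when the sequence is lacunary and few near coincidences $h\lambda_k\approx h'\lambda_l$ have errors of the same size. Exact coincidences are not counted. Related two-term Diophantine conditions govern the central limit theorem for lacunary sums \cite{AB}.

\begin{mainthrm}\label{main}
There is an absolute constant $C$ with the following property. Let $\{\lambda_k\}$ be as above, let $\{\theta_k\}$ be real numbers, and let $\mathbb N$ be partitioned into sets $\mathcal C_1,\mathcal C_2,\dots$. Then the set of $x\in[0,1]$ such that
\[
\mathcal D\big(\lambda_kx+\theta_k: k\in\mathcal C_j,\ k\le N\big)\le C\,R(N)^7(\log N)^4
\]
for all $j$ and all $N\ge2$ has Hausdorff dimension $1$.
\end{mainthrm}

We have not tried to optimize the exponents. There are lacunary sequences with $R(N)\asymp N$, such as the one given by $\lambda_{k+1}=2\lambda_k+\lambda_{H/2}$ for $H/2\le k<H$. The theorem says nothing about them, and we do not know whether every lacunary sequence has a dilation with $ND_N\le(\log N)^{O(1)}$.

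The proof draws the digits of $x$ at random, with a small bias against the discrepancy accumulated so far. The form of the bias comes from the self-balancing walk of R. Alweiss, Y. P. Liu, and M. Sawhney \cite{ALS}. Biased sampling was used earlier to reduce discrepancy in \cite{DFGR}. The walk of \cite{ALS} needs vectors that are fixed in advance, and no method beats $\sqrt N$ when the vectors may depend arbitrarily on earlier choices. Our vectors do depend on earlier digits. The new ingredient, Theorem \ref{balance}, shows that such dependence is harmless if each conditional covariance is revealed at only a few times and each time reveals only a few of them.

\subsection{Application I: Normality in countably many bases}

For one integer base, M. B. Levin \cite{Levin99} constructed $x$ with $D_N\ll(\log N)^2/N$. For a countable set of real bases he obtained $D_N\ll(\log N)^3/\sqrt N$ \cite{Levin79}. For integer bases the latter bound was improved as follows \cite{ABSS}.

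\begin{thrm}[C. Aistleitner, V. Becher, A.-M. Scheerer, and T. A. Slaman]
There is a computable $x$ with $D_N(\{b^nx\})\ll_b N^{-1/2}$ for every integer $b\ge2$.
\end{thrm}

Those authors describe $N^{-1/2}$ as a barrier for their probabilistic method. They also record Y. Bugeaud's question of whether the best rate for one base can be attained in all bases together. We obtain the best rate, up to logarithms, for families of Cantor bases with no arithmetic hypothesis relating the bases.

\begin{thrm}\label{family}
Let $Q^{(1)},Q^{(2)},\dots$ be basic sequences, and let $a_j\ne0$ and $c_j$ be real numbers. The set of $x$ such that, for every $j$,
\[
D_N\big(\mathscr O_{Q^{(j)}}(a_jx+c_j)\big)\ll_j\frac{(\log\log Q^{(j)}_N)^{25}}{N}\qquad(N\to\infty)
\]
has Hausdorff dimension $1$. If $\log q^{(j)}_n\le n^{O(1)}$, the right side is $O_j((\log N)^{25}/N)$.
\end{thrm}

For example, the family may contain all computable bounded basic sequences, the factorial base, and the primorial base. Using the maps $x$ and $c-x$, we see that every real number $c$ is a sum of two numbers with discrepancy $O((\log N)^{25}/N)$ in each of these bases.

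\subsection{Application II: Polynomial subsequences}

The main theorem of \cite{AM} prescribes general distribution functions along polynomial subsequences. It assumes $q_n\to\infty$ and gives no rate. For the uniform distribution we can allow bounded $Q$ and give a nearly optimal rate.

\begin{thrm}\label{poly}
Suppose that $\log q_n\le n^{O(1)}$. There is a set of Hausdorff dimension $1$ on which
\[
D_N(\{Q_{p(n)}x\})\ll_p(\log N)^{25}/N
\]
for every nonconstant $p\in\mathbb Z[X]$ with positive leading coefficient. The finitely many $n$ with $p(n)\le0$ are omitted.
\end{thrm}

\subsection{Application III: Constructing examples}

P. Lafer asked for a construction of a $Q$-distribution normal number for arbitrary $Q$; see \cite{AM}. Constructions under growth hypotheses appear in \cite{Mance,AM,AMV}, with discrepancy estimates for certain $Q$ in \cite{Mance}. A. A. Beros and K. A. Beros \cite{Beros} found a basic sequence with no computable distribution normal number, so a general construction needs access to $Q$. That access suffices for a nearly optimal rate.

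\begin{thrm}\label{comp}
\ \begin{enumerate}
\item For every basic sequence $Q$, the set of $x$ with $D_N(\mathscr O_Q(x))\ll(\log N)^{11}/N$ has Hausdorff dimension $1$ and contains a number computable from $Q$.
\item If $(j,n)\mapsto q_n^{(j)}$ is computable, $a_j=1$, and $c_j=0$, then the set in Theorem \ref{family} contains a computable number.
\end{enumerate}
\end{thrm}

\subsection{Application IV: Classical lacunary sequences}

The next theorem covers $2^k-1$, $\lfloor\beta^k\rfloor$, the Fibonacci numbers, and $\binom{2k}{k}$.

\begin{thrm}\label{classical}
Suppose that one of the following holds.
\begin{enumerate}
\item $\lambda_k=c\beta^k+O(1)$ with $c>0$ and $\beta>1$.
\item Each $\lambda_{k+1}/\lambda_k$ is a rational number, at least some fixed $q>1$, with denominator $k^{O(1)}$.
\end{enumerate}
Then for any real numbers $\theta_k$, the set of $x$ with $D_N(\{\lambda_kx+\theta_k\})\ll(\log N)^{18}/N$ has Hausdorff dimension $1$.
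\end{thrm}

\subsection{Application V: Joint distribution in several bases}

The method also controls the correlations between orbits in different bases.

\begin{thrm}\label{joint}
Let $2\le g_1<\dots<g_r$ be integers. There is a constant $C(r)$ such that, on a set of $x$ of Hausdorff dimension $1$, the sequence $\{(g_1^nx,\dots,g_r^nx)\bmod 1\}$ has discrepancy $O((\log N)^{C(r)}/N)$ with respect to axis-parallel boxes.
\end{thrm}

\section{Main theorem and construction}

\subsection{Balancing martingales}

Let $U$ be Lebesgue measure on $[0,1]^T$, and let $\F_t$ be generated by the coordinates $\omega_1,\dots,\omega_t$. Write $\Delta_tX=\E_U[X|\F_t]-\E_U[X|\F_{t-1}]$. We use $|\cdot|$ for Euclidean and operator norms and $\preceq$ for the order on symmetric matrices. For a nonempty finite subset $\A$ of the unit ball of $\mathbb R^d$, put $\|Y\|_\A=\max_{a\in\A}|\ip aY|$.

\begin{thrm}\label{balance}
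Let $\mathcal T\subseteq\{1,\dots,T\}$ and $n\ge\max\{\#\mathcal T,\#\A,3\}$. For $t\in\mathcal T$, let $\xi_t$ be an $\F_t$-measurable vector with $\E_U[\xi_t|\F_{t-1}]=0$ and $|\ip Y{\xi_t}|\le\|Y\|_\A$ for all $Y$. Put $\Sigma_t=\E_U[\xi_t\xi_t^{\mathsf T}|\F_{t-1}]$. Suppose that there are fixed sets $Z_t$ with $t\in Z_t\subseteq\{1,\dots,t\}$ such that
\begin{enumerate}
\item each $Z_t$ has at most $K$ elements, and each time lies in at most $K$ of the $Z_t$;
\item $\sum_{\tau\notin Z_t}|\Delta_\tau\Sigma_t|\le n^{-2}$ everywhere.
\end{enumerate}
Then there is a probability measure $P$ on $[0,1]^T$, under which each $\omega_t$ has conditional density at most $2$ given $\F_{t-1}$, such that with $P$-probability at least $1-1/n$
\[
\max_v\Big\|\sum_{t\in\mathcal T,\ t\le v}\xi_t\Big\|_\A\ll K^3(\log n)^2 .
\]
The implied constant is absolute.
\end{thrm}

We need two standard inequalities. The first is D. Freedman's \cite{Freedman}. If a martingale $M$ starts at $0$, has increments bounded by $2$, and has sum of conditional variances $V$, then
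\begin{equation}\label{freedman}
P\big(\max_\tau|M_\tau|\ge B,\ V\le w\big)\le2\exp\Big(-\frac{B^2}{2w+4B/3}\Big).
\end{equation}
The second is usually attributed to Garsia and Neveu.

\begin{lem}\label{garsia}
If $W_\tau\ge0$ and $\sum_\tau W_\tau\le w$, then $V=\sum_\tau\E[W_\tau|\F_{\tau-1}]$ satisfies $\E e^{V/2w}\le2$.
\end{lem}

\begin{proof}
Put $a_\tau=\E[W_\tau|\F_{\tau-1}]$. Then $\E[\sum_{\tau'\ge\tau}a_{\tau'}|\F_{\tau-1}]\le w$ and $V^k\le k!\sum_{\tau_1\le\dots\le\tau_k}a_{\tau_1}\cdots a_{\tau_k}$. Summing out the last index repeatedly gives $\E V^k\le k!\,w^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{balance}]
Put $\ell=\log n$, $\sigma=120K\ell$, and $B=30\sigma\ell$, so that $B/\sigma^2=1/(4K)$. The hypothesis on $\xi_t$ gives $|\xi_t|\le1$. Let $Z_t'=Z_t\setminus\{t\}$ and
\[
\Gamma_t=\E_U\Sigma_t+\sum_{\tau\in Z'_t}\Delta_\tau\Sigma_t+n^{-2}I.
\]
Then $\Sigma_t\preceq\Gamma_t\preceq\Sigma_t+2n^{-2}I$, and $\Delta_\tau\Gamma_t=0$ unless $\tau\in Z_t'$.

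\emph{The measure.} Each $Z_t$ meets fewer than $K^2$ of the others. So we may color $\mathcal T$ with $K^2$ colors in such a way that the sets $Z_t$ of any one color are disjoint. Let $t^-$ be the previous time with the color of $t$, and put $S_{t^-}=0$ if there is none. Put $\rho_t=0$ for $t\notin\mathcal T$. For $t\in\mathcal T$, define recursively
\begin{align*}
w_t&=\prod_{\tau\in Z'_t}(1+\rho_\tau)^{-1},\qquad G_t=w_t\Gamma_t,\\
\rho_t&=-\sigma^{-2}w_t\ip{S_{t^-}}{\xi_t}\,\mathbf 1_{\{\|S_{t^-}\|_\A\le B\}},\\
\eta_t&=\xi_t-\E_U[(1+\rho_t)\xi_t|\F_{t-1}],\\
S_t&=(I-\sigma^{-2}G_t)S_{t^-}+\eta_t .
\end{align*}
By induction, $1/2\le w_t\le2$ and $|\rho_t|\le1/(2K)$. Also $\E_U[\rho_t|\F_{t-1}]=0$. Hence $dP=\prod_t(1+\rho_t)\,dU$ is a probability measure with conditional densities $1+\rho_t\le2$.

Write $X^\tau=\E_P[X|\F_\tau]$. We have
\begin{equation}\label{basic}
|\eta_t|\le2,\qquad \eta_t^{t-1}=0,\qquad(\eta_t\eta_t^{\mathsf T})^{t-1}\preceq4G_t,\qquad0\preceq G_t\preceq4I .
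\end{equation}
In particular each $I-\sigma^{-2}G_t$ is a contraction, so $|S_t|\le2n$. Moreover,
\begin{equation}\label{Ybound}
\ip Y{G_tY}\le2B^2+16\le3B^2\quad\text{whenever }\|Y\|_\A\le B\text{ and }|Y|\le2n .
\end{equation}
This holds at every sample point, so it also holds for each $G_t^\tau$.

\emph{A product rule.} The weights $w_t$ undo the bias at the times that reveal $\Gamma_t$. Precisely,
\[
G_t^\tau=\E_U[\Gamma_t|\F_\tau]\prod_{\tau'\in Z'_t,\ \tau'\le\tau}(1+\rho_{\tau'})^{-1}.
\]
Indeed, the right side ends at $G_t$ and changes only at times $\tau\in Z_t'$. At such a time the new factor cancels the conditional density, so the right side is a $P$-martingale.

Thus $G_t^\tau$ changes only at times in $Z_t'$, while $\eta_t^\tau$ changes only at time $t$. Within one color these sets of times are disjoint. A product of bounded martingales is a martingale if at most one factor changes at each time. Therefore \emph{the conditional expectation of a product of distinct factors $G_t$, $\eta_t$ of one color is the product of their conditional expectations.} In particular, $S_t^\tau$ is obtained by running the recursion for $S$ with every $G$ and $\eta$ replaced by $G^\tau$ and $\eta^\tau$.

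\emph{An energy bound.} Fix $a\in\A$ and $v\in\mathcal T$, and let $t$ run over the times $t\le v$ with the color of $v$. Define $u_v=a$ and $u_{t^-}=(I-\sigma^{-2}G_t)u_t$, and put $X_t=\ip{u_t}{G_tu_t}$. Since $|u_t|^2-|(I-\sigma^{-2}G_t)u_t|^2\ge\sigma^{-2}X_t$, we have $|u_t|\le1$ and
\begin{equation}\label{energy}
\sum_tX_t\le\sigma^2 .
\end{equation}
The vector $u_t$ involves only factors later than $t$, so $(G_tu_t)^\tau=G_t^\tau u_t^\tau$. Expanding the nonnegative quantity $\ip{u_t-u_t^\tau}{G_t(u_t-u_t^\tau)}^\tau$ now gives
\begin{equation}\label{jensen}
\ip{u_t^\tau}{G_t^\tau u_t^\tau}\le X_t^\tau .
\end{equation}

\emph{Concentration.} Consider the martingales $M_\tau=\ip a{S_v^\tau}$ for $a\in\A$ and $v\in\mathcal T$. There are at most $n^2$ of them, and each starts at $0$. Stop all of them at the first time that one exceeds $B$ in absolute value.

Fix $a$ and $v$ again. By the product rule, $M$ changes at time $\tau$ only if $\tau\in Z_t$ for one of the times $t$ above, and this $t$ is unique. Put $u=u_t^{\tau-1}$.

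If $\tau=t$, the increment is $\ip u{\eta_t}$. By \eqref{basic} and \eqref{jensen}, it is at most $2$ in absolute value and has conditional variance at most $4X_t^{\tau-1}$.

If $\tau\in Z_t'$, the increment is
\[
-\sigma^{-2}\ip u{(G_t^\tau-G_t^{\tau-1})Y},\qquad Y=S_{t^-}^{\tau-1}.
\]
If we have not stopped by time $\tau-1$, then $\|Y\|_\A\le B$. By the Cauchy--Schwarz inequality and \eqref{Ybound}, the increment is at most $4\sqrt3B/\sigma^2\le2$ in absolute value. By the same facts and \eqref{jensen}, its conditional variance is at most
\[
\sigma^{-4}\,\E_P\big[\ip u{G_t^\tau Y}^2\,\big|\,\F_{\tau-1}\big]\le3B^2\sigma^{-4}\ip u{G_t^{\tau-1}u}\le X_t^{\tau-1}/K .
\]

By \eqref{energy}, the sum $V$ of the conditional variances of the stopped martingale is bounded by a sum as in Lemma \ref{garsia} with $w=5\sigma^2$. So $P(V>60\sigma^2\ell)\le2n^{-6}$. By \eqref{freedman}, the stopped martingale exceeds $B$ in absolute value with probability at most $4n^{-6}$. Hence with probability at least $1-4n^{-4}\ge1-1/n$ we never stop, and $\|S_v\|_\A\le B$ for all $v$.

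On this event the indicator in $\rho_t$ always equals $1$, so
\[
S_t-S_{t^-}-\xi_t=\sigma^{-2}w_t(\Sigma_t-\Gamma_t)S_{t^-}.
\]
The right side has norm at most $1/n$. Summing over times and colors bounds every partial sum of the $\xi_t$ by $K^2B+1$.
\end{proof}

\subsection{The construction}\label{construction}

Write $e(z)=e^{2\pi iz}$ and fix an integer $s\ge1$. For each $H$, suppose that we are given a nonempty set $\A_H$ of at most $H^s$ vectors in the unit ball of some $\mathbb R^d$. For each $k$ in block $H$, suppose that we are given an $\mathbb R^d$-valued function
\[
f_k(x)=\sum_{\nu\in\Lambda_k}c_{k,\nu}e(\nu x)
\]
such that, for all $\nu\in\Lambda_k$, all $Y$, and all $x$,
\begin{equation}\label{fk}
\#\Lambda_k\le H^s,\qquad\lambda_k/2\le|\nu|\le H^s\lambda_k,\qquad|\ip Y{f_k(x)}|\le\|Y\|_{\A_H}.
\end{equation}
Then $|f_k|\le1$, and taking mean values shows that $|c_{k,\nu}|\le1$.

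A \textbf{scale} is an interval $[H^j\lambda_{H/2},H^{j+1}\lambda_{H/2})$ with $j\ge0$ an integer. The index $k$ \textbf{meets} a scale if that scale contains $|\nu-\nu'|$ for some $\nu\in\Lambda_k$, some $l\le k$ in the block, and some $\nu'\in\Lambda_l$. Let $K_H$ be a number such that, within block $H$,
\begin{itemize}
\item[(a)] each interval $[y,Hy]$ contains at most $K_H$ of the terms $\lambda_k$;
\item[(b)] each scale is met by at most $K_H$ indices;
\item[(c)] each index meets at most $K_H$ scales.
\end{itemize}

\begin{thrm}\label{trig}
There is a constant $C_s$ such that the set of $x\in[0,1]$ satisfying
\begin{equation}\label{goal}
\max_{v\le H}\Big\|\sum_{H/2<k\le v}f_k(x)\Big\|_{\A_H}\le C_sK_H^7(\log H)^2
\end{equation}
for every $H$ has Hausdorff dimension $1$.
\end{thrm}

Put $A=4s+8$ and $\delta_1=1/\lambda_1$. For each $H$ let $b=H^A$, let $T\ge0$ be the least integer with $\delta_{H/2}b^{-T}\le1/\lambda_H$, and put $\delta_H=\delta_{H/2}b^{-T}$. By induction,
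\begin{equation}\label{delta}
1/(b\lambda_H)\le\delta_H\le1/\lambda_H .
\end{equation}
Given a starting point $y_0$, block $H$ adds $T$ continuous digits $\omega_t\in[0,1]$:
\[
y_t=y_0+\sum_{\tau\le t}\epsilon_\tau\omega_\tau,\qquad\epsilon_\tau=\delta_{H/2}b^{-\tau}.
\]

\begin{lem}\label{block}
For every $y_0$ there is a law for $(\omega_1,\dots,\omega_T)$, with conditional densities at most $2$, under which the following holds with probability at least $1-1/(7H)$. The inequality \eqref{goal} for this $H$ is true for all $x$ with $|x-y_T|\le\delta_H$.
\end{lem}

\begin{proof}
Write $K=K_H$. For $\nu\neq0$, put $L(\nu)=\log_b(|\nu|\delta_{H/2})$, and let $\mathcal I(\nu)$ be the set of integers $\tau\ge1$ with $L(\nu)-2<\tau<L(\nu)+1$. Put $\mathcal I(0)=\emptyset$. Let $\phi(z)=\int_0^1e(z\omega)\,d\omega$, so that $|\phi(z)|\le\min\{1,1/|z|\}$. For $\tau\le t$,
\begin{equation}\label{diff}
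\Delta_\tau e(\nu y_t)=e(\nu y_{\tau-1})\big(e(\nu\epsilon_\tau\omega_\tau)-\phi(\nu\epsilon_\tau)\big)\prod_{\tau<\tau'\le t}\phi(\nu\epsilon_{\tau'}).
\end{equation}
This has modulus at most $2\pi b^{L(\nu)-\tau}$. When $\tau<t$, its modulus is also at most $2b^{\tau+1-L(\nu)}$. Therefore
\begin{equation}\label{local}
\sum_{\tau<t,\ \tau\notin\mathcal I(\nu)}|\Delta_\tau e(\nu y_t)|\le9/b ,
\end{equation}
and the term $\tau=t$ may be included if $L(\nu)\le t-1$.

Discard the indices with $\lambda_k<b^4\lambda_{H/2}$ or $\lambda_k>b^{-4}\lambda_H$. By (a) they contribute $O_s(K)$ to \eqref{goal}, and we may assume that some index remains. By \eqref{delta}, each remaining frequency $\nu\in\Lambda_k$ satisfies $2\le L(\nu)\le T-3$. Hence $|\E_Ue(\nu y_T)|\le1/b$, and $|e(\nu x)-e(\nu y_T)|\le2\pi b^{-3}$ when $|x-y_T|\le\delta_H$.

Put $t_k=\lfloor L(\lambda_k)\rfloor$. Then $\mathcal I(\nu)\subseteq[t_k-3,t_k+3]$ for $\nu\in\Lambda_k$. So \eqref{local} gives, for $|x-y_T|\le\delta_H$,
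\begin{equation}\label{approx}
\Big|f_k(x)-\sum_{|t-t_k|\le3}\Delta_tf_k(y_T)\Big|\le11H^s/b\le1/H .
\end{equation}
For $1\le t\le T$, let $J_t$ be the set of remaining indices $k$ with $|t_k-t|\le3$. By (a), $\#J_t\le m:=7AK$. Define
\[
\mathcal T=\{t:J_t\ne\emptyset\},\qquad\xi_t=\frac1{2m}\sum_{k\in J_t}\Delta_tf_k(y_T),\qquad n=7H^s .
\]
Then $\#\mathcal T\le n$, and $|\ip Y{\xi_t}|\le\|Y\|_{\A_H}$ by \eqref{fk}.

By \eqref{diff}, $\Sigma_t$ is a sum of at most $m^2H^{2s}$ terms. Each is a constant matrix of norm at most $1/(4m^2)$ times $e((\nu-\nu')y_{t-1})$, with $\nu\in\Lambda_k$, $\nu'\in\Lambda_l$, and $k,l\in J_t$. Let $Z_t$ be the part of $\{1,\dots,t\}$ covered by $\{t-1,t\}$ and the sets $\mathcal I(\nu-\nu')$. By \eqref{local},
\[
\sum_{\tau\notin Z_t}|\Delta_\tau\Sigma_t|\le3H^{2s}/b\le n^{-2}.
\]

If $|\nu-\nu'|<\lambda_{H/2}$, then $\mathcal I(\nu-\nu')$ is empty. Otherwise $|\nu-\nu'|$ lies in a scale met by $\max\{k,l\}$. One scale accounts for at most $4$ times $\tau$, and one time $\tau$ arises from at most $3A+1$ scales. So (c) gives $\#Z_t\le2+4mK$. Since each index lies in at most $7$ of the sets $J_t$, (b) shows that each $\tau$ lies in at most $2+7(3A+1)K$ of the sets $Z_t$. Theorem \ref{balance} therefore applies with $O_s(K^2)$ in place of $K$.

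Finally, let $v$ be a remaining index. By \eqref{approx}, the sum of $f_k(x)$ over the remaining $k\le v$ differs from $2m\sum_{t\le t_v}\xi_t$ by $O(m)$, since only indices in $J_{t_v}$ can be counted differently in the two sums. So its $\A_H$-norm is $O_s(K\cdot K^6(\log H)^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trig}]
Start at $0$ and apply Lemma \ref{block} for $H=2,4,\dots$, using the final point of each block as the starting point of the next. The laws in the lemma depend measurably on $y_0$. Renumbering the digits consecutively, we obtain a random number $x=\sum_{t\ge1}\epsilon_t\omega_t\in[0,1]$. The ratios $\epsilon_t/\epsilon_{t+1}$ are at least $2$ and tend to infinity. The digits after block $H$ add at most $\delta_H$. Thus \eqref{goal} holds for every $H$ with probability at least $6/7$.

Let $J$ be an interval with $\epsilon_{t+1}\le|J|<\epsilon_t$. For $\tau\le t$, the event $x\in J$ confines $\omega_\tau$ to an interval, determined by the earlier digits, of length $(|J|+2\epsilon_{\tau+1})/\epsilon_\tau$. This length is at most $3\epsilon_{\tau+1}/\epsilon_\tau$ for $\tau<t$, and at most $3|J|/\epsilon_t$ for $\tau=t$. All conditional densities are at most $2$, so
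\[
P(x\in J)\le6^t|J|/\epsilon_1=|J|^{1-o(1)}\qquad(|J|\to0).
\]
By the mass distribution principle, every set of positive probability has Hausdorff dimension $1$.
\end{proof}

\subsection{Proof of Main Theorem \ref{main}}\label{mainproof}

Fix $H$, and put $\gamma=1+\log H$ and $R=\max_yr(H,y)$. Define
\[
V(z)=\big(h^{-1/2}\cos2\pi hz,\ h^{-1/2}\sin2\pi hz\big)_{1\le h\le H},
\]
so that $|V(z)|^2\le\gamma$. Take one orthogonal copy of $\mathbb R^{2H}$ for each class $\mathcal C_j$ that meets block $H$. Let $f_k(x)$ be $V(\lambda_kx+\theta_k)/(2\sqrt\gamma)$, placed in the copy belonging to the class of $k$.

In each copy, let $\A_H$ contain the vectors $V(i/7H)/\sqrt\gamma$ for $0\le i<7H$. By Bernstein's inequality, the maximum modulus of a trigonometric polynomial of degree $H$ is at most twice its maximum on this grid. This gives the last condition in \eqref{fk}.

We also use the Selberg polynomials \cite[Chapter 1]{Montgomery}. For an interval $I$, these are real trigonometric polynomials $S^-\le\mathbf 1_I\le S^+$ of degree at most $H$, with mean values $|I|\pm1/(H+1)$ and with $|\widehat{S^\pm}(h)|\le2/|h|$ for $h\ne0$. Thus $S^\pm(z)-\widehat{S^\pm}(0)=\ip{a^\pm}{V(z)}$ with $|a^\pm|^2\le16\gamma$. In each copy, add to $\A_H$ the vectors $a^\pm/(4\sqrt\gamma)$ for the intervals $[0,i/H)$, $1\le i\le H$. We may take $s=5$.

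Conditions (a) and (b) hold with $R$ by definition; for (a), take $h=1$ and $h'=0$. For (c), fix $k$. The values $|h\lambda_k-h'\lambda_l|$ that are at least $\lambda_k/(2H)$ occupy at most $5$ scales. A smaller value forces $\lambda_l>\lambda_k/(2H)$, which leaves at most $2R$ choices of $l$. If $(h,h')$ and $(g,g')$ both give smaller values for the same $l$, then
\begin{equation}\label{prop}
|g'h-h'g|\lambda_k=|g'(h\lambda_k-h'\lambda_l)-h'(g\lambda_k-g'\lambda_l)|<\lambda_k .
\end{equation}
So the pairs are proportional. All the smaller values for this $l$ then lie within a factor $H$ of each other, and they occupy at most $2$ scales. Hence we may take $K_H=9R$.

Suppose that $x$ satisfies \eqref{goal}. Testing against the vectors $a^\pm$ and rounding endpoints to multiples of $1/H$, we get
\begin{equation}\label{blockdisc}
\mathcal D\big(\lambda_kx+\theta_k:k\in\mathcal C_j,\ H/2<k\le v\big)\ll R^7(\log H)^3
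\end{equation}
for all $j$ and all $v\le H$. Now apply Theorem \ref{trig} and sum over $H\le2N$. \qed

\section{Applications}

\subsection{Proof of Theorem \ref{family} and Theorem \ref{poly}}

A \textbf{chain} is an increasing sequence of positive real numbers in which the ratio of consecutive terms is an integer. Two chains can come extremely close to each other. The next lemma shows that they rarely do so with errors of the same size.

\begin{lem}\label{gap}
Let $\mathcal P$ and $\mathcal P'$ be chains, and let $y\ge1$ and $X\ge16$. There are $O(\log H\log\log X)$ elements $\alpha\le X$ of $\mathcal P$ such that $y\le|h\alpha-h'\beta|\le Hy$ for some $\beta\le\alpha$ in $\mathcal P'$ and some integers $1\le h\le H$, $|h'|\le H$.
\end{lem}

\begin{proof}
Every such $\alpha$ is at least $y/(2H)$, so $O(\log H)$ of them are at most $H^6y$. For each larger one, write $h'\beta=h\alpha(1+\varepsilon)$. Then
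\[
y/(H\alpha)\le|\varepsilon|\le Hy/\alpha\le1/2 ,
\]
so $h'\ge1$ and $\beta\ge\alpha/(2H)$.

Take two of these elements whose ratio $a=\alpha_2/\alpha_1$ exceeds $H^2$. Then $|\varepsilon_2|<|\varepsilon_1|$ and $\beta_2\ge\beta_1$. Both $a$ and $\beta_2/\beta_1$ are integers, so
\[
\frac{1+\varepsilon_2}{1+\varepsilon_1}=\frac{h_2'h_1(\beta_2/\beta_1)}{h_2h_1'a}
\]
is a rational number other than $1$ with denominator at most $H^2a$. Hence $1/(H^2a)\le4|\varepsilon_1|\le4Hy/\alpha_1$. In terms of $z_i=\alpha_i/(4H^3y)\ge2$, this says that $z_2\ge z_1^2$.

So the larger elements are covered by $O(\log\log X)$ intervals $[\alpha,H^2\alpha]$. Each of these contains $O(\log H)$ elements of $\mathcal P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
Reflection preserves discrepancy, so we may assume that $a_j>0$. Let chain $j$ consist of the numbers $a_jQ_n^{(j)}$ that are at least $2^{2^{j^2}}$. Give the term $a_jQ_n^{(j)}$ the shift $c_jQ_n^{(j)}$. Add the chain $\{2^n\}_{n\ge1}$, with zero shifts. List all the terms, with multiplicity, in non-decreasing order as $\{\lambda_k\}$, and let the classes be the chains.

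We have $\lambda_H\le2^H$, so $O(\sqrt{\log H})$ chains meet block $H$. Applying Lemma \ref{gap} to each pair of them gives $R(N)\ll(\log N)^3$. Main Theorem \ref{main} now bounds $\mathcal D$ by $O((\log k)^{25})$ for the part of any chain up to index $k$. Since $k\ll(\log\lambda_k)^2$, we have $\log k\ll\log\log\lambda_k$ for large $k$. Only finitely many terms of each orbit were left out, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
For large $n$, the numbers $Q_{p(n)}$ are the partial products of a basic sequence, and $\log\log Q_{p(n)}\ll_p\log n$. There are countably many $p$, so Theorem \ref{family} applies.
\end{proof}

\subsection{Proof of Theorem \ref{comp} and Theorem \ref{classical}}

\begin{proof}[Proof of Theorem \ref{comp}]
For (1), take $\lambda_k=Q_k$. If $\lambda_l\le\lambda_k/(2H)$, then $|h\lambda_k-h'\lambda_l|\ge\lambda_k/2$. Otherwise this number is a multiple of $\lambda_l$. So every nonzero value lies in $[\lambda_k/(2H),2H\lambda_k]$, which gives $R(N)\ll\log N$. Main Theorem \ref{main} gives the statement on dimension.

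In both (1) and (2), the $\lambda_k$ are integers and the shifts are zero. The $\lambda_k$, the classes, and the rational numbers $\delta_H$ are computable from the data. Put $x_1=0$. Given $x_{H/2}$, consider the finitely many rational points
\[
x_{H/2}+i\delta_H,\qquad0\le i<\delta_{H/2}/\delta_H .
\]
At each of them, compute the maximum over $j$ and $v$ of the left side of \eqref{blockdisc}. Let $x_H$ be the first point at which this maximum is smallest.

Apply Lemma \ref{block} with $y_0=x_{H/2}$. One of our points lies within $\delta_H$ of a successful $y_T$, so $x_H$ satisfies \eqref{blockdisc}. The intervals $[x_H,x_H+\delta_H]$ are nested and shrink to a number $x$ that is computable from the data.

For all but at most $R(H)$ indices in block $H$ we have $\lambda_k\le\lambda_H/H$, and hence $|\lambda_kx-\lambda_kx_H|\le1/H$. Passing from $x_H$ to $x$ therefore changes the left side of \eqref{blockdisc} by $O(R(H))$. So $x$ satisfies the same estimates.
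\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
We may discard finitely many terms, and it suffices to show that $r(H,y)\ll(\log H)^2$ for large $H$.

In case (1),
\[
h\lambda_k-h'\lambda_l=c\beta^k(h-h'\beta^{l-k})+O(H),
\]
and the error is negligible because $y\ge\lambda_{H/2}$. The number $|h-h'\beta^{l-k}|$ lies in $[1/(2H),2H]$ unless $k-l\ll\log H$. For each such value of $k-l$, the smaller numbers lie within a factor $H$ of each other, as in \eqref{prop}. So for a given $y$, the index $k$ lies in one of $O(\log H)$ ranges of length $O(\log H)$.

In case (2), either $|h\lambda_k-h'\lambda_l|\ge\lambda_k/2$, or $k-l\ll\log H$ and $\lambda_k/\lambda_l$ has denominator at most $\exp(O(\log^2H))$. In the second situation $\lambda_l\ge\lambda_k/(2H)$. So every nonzero value is within a factor $\exp(O(\log^2H))$ of $\lambda_k$, which leaves $O(\log^2H)$ choices of $k$.
\end{proof}

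\subsection{Proof of Theorem \ref{joint}}

Implied constants may depend on the bases, but exponents depend only on $r$. List the numbers $g_j^n$ in non-decreasing order as $\{\lambda_k\}$. An index $k$ in block $H$ corresponds to a pair $(j,n)$ with $n\asymp H$. We take $f_k=0$ in finitely many initial blocks, so we may assume that $H$ is large.

Define $V$ as in Section \ref{mainproof}, but with degree $H^2$, and put $\tilde V=(1,V)$. Let $f_k(x)$ be
\[
\tilde V(g_1^nx)\otimes\dots\otimes\tilde V(g_{j-1}^nx)\otimes V(g_j^nx),
\]
placed in an orthogonal summand reserved for $j$ and divided by $(C\log H)^{r/2}$ with $C$ large. Its frequencies are $\sum_{i\le j}h_ig_i^n$ with $|h_i|\le H^2$ and $h_j\ne0$, so they lie in $\pm[\lambda_k/2,2H^2\lambda_k]$. Bernstein's inequality in each variable gives a set $\A_H$ of $H^{O(r)}$ vectors for which \eqref{fk} holds.

We claim that $K_H\ll(\log H)^2$. We use the following consequence of the theorem of A. Baker and G. W\"ustholz \cite{BW}. For fixed integers $g,g'\ge2$, if $1\le h,h'\le H^2$ and $n,n'\ll H$, then
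\[
hg^n=h'(g')^{n'}\qquad\text{or}\qquad|hg^n-h'(g')^{n'}|\ge g^n\exp(-O(\log^2H)).
\]
Consider $\nu-\nu'$ with $\nu\in\Lambda_k$ and $\nu'\in\Lambda_l$, where $l\le k$ corresponds to $(j',n')$. If $\lambda_l<\lambda_k/(8H^2)$, then $|\nu-\nu'|\ge\lambda_k/4$. Otherwise $n'\log g_{j'}=n\log g_j+O(\log H)$.

In the second case, the powers $g_i^n$ are separated from each other by factors at least $e^{cH}$ for some $c>0$, and so are the powers $g_i^{n'}$. So the terms of $\nu-\nu'$ fall into groups of at most two, with the powers in different groups separated by factors at least $e^{cH/3}$. The sum of a group is either zero or within a factor $\exp(O(\log^2H))$ of one of its powers. The largest group with nonzero sum dominates the others.

In both cases, either $\nu=\nu'$ or
\[
\log|\nu-\nu'|=\alpha n+O(\log^2H),
\]
where $\alpha$ belongs to a fixed finite set of positive numbers. This gives (b) and (c), and (a) is clear. The claim follows.

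We may add to $\A_H$ the normalized coefficient vectors of any $H^{O(r)}$ products $\psi_1(z_1)\cdots\psi_j(z_j)$. Here the $\psi_i$ are real trigonometric polynomials of degree at most $H^2$ with $|\hat\psi_i(h)|\le2/\max\{1,|h|\}$, and $\hat\psi_j(0)=0$. On the set given by Theorem \ref{trig}, the partial sums of each such product within a block are at most $(\log H)^{O(r)}$.

First let $\psi_1=\dots=\psi_{j-1}=1$, and let $\psi_j$ run over the centered Selberg polynomials used in Section \ref{mainproof}. This gives
\begin{equation}\label{oned}
ND_N(\{g_j^nx\})\ll(\log N)^{O(r)}\qquad(1\le j\le r).
\end{equation}

Next let the $\psi_i$ run over the Fej\'er means of order $H^2$ of the indicators of intervals with endpoints in $H^{-1}\mathbb Z$, with $\psi_j$ centered. For any interval $I$, one of these means takes values in $[0,1]$, has integral $|I|+O(1/H)$, and is within $O(1/H)$ of $\mathbf 1_I$ at distance more than $2/H$ from the endpoints of $I$. By \eqref{oned}, at most $(\log H)^{O(r)}$ of the relevant points $g_i^nx$ lie closer than this to an endpoint. Summing over blocks, we find that for all intervals $I_1,\dots,I_j$,
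\[
\sum_{n\le N}\big(\mathbf 1_{I_j}(g_j^nx)-|I_j|\big)\prod_{i<j}\mathbf 1_{I_i}(g_i^nx)\ll(\log N)^{O(r)},
\]
with arguments taken mod $1$. Multiply by $\prod_{i>j}|I_i|$ and sum over $j$. The left side telescopes to the counting error for the box $I_1\times\dots\times I_r$. \qed

\end{document}
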